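# Weights for constructible sheaves of spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a theory of weights for constructible sheaves on algebraic varieties, with coefficients ranging from finite fields to the sphere spectrum. It has six operations, Verdier duality and Deligne's weight estimates. The construction rests on a strongly monoidal synthetic lift of an arbitrary realization of motivic spectra. This also provides the synthetic real and étale realizations sought by Haine and Pstrągowski. With finite coefficients, we extend the mixed modular derived category of Achar and Riche to all varieties. With sphere coefficients, we obtain a topological model for completed stratified Tate motivic spectra.

## 1. Introduction

### 1.1. Motivation and overview

Much of the force of the theory of weights comes from attaching weights to sheaves, and not only to cohomology groups. The two classical theories, mixed $\ell$-adic sheaves [De, BBD] and mixed Hodge modules [Sa], require coefficients of characteristic zero.

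Over a point this restriction can be removed. Gillet and Soulé [GS] defined weights on integral cohomology, and Bondarko [Bo1] explained them through weight structures. Haine and Pstrągowski [HP] reached the stable homotopy type by lifting Betti realization to a functor $\mathrm{Be}_{\mathrm{syn}}$ with values in synthetic spectra.

Their functor is only lax monoidal, so it cannot serve as a change of coefficients for sheaves. Its real and étale versions were left as conjectures. We first solve both of these problems, and then build the sheaf theory.

Throughout, $k$ is a perfect field of exponential characteristic $e$. A *variety* is a separated $k$-scheme of finite type, and $\mathrm{SH}(S)$ means $\mathrm{SH}(S)[1/e]$.

### 1.2. Monoidal synthetic realizations

A *realization* is a symmetric monoidal left adjoint $\mathrm{Re}\colon \mathrm{SH}(k)\to\mathcal C$, where $\mathcal C$ is stable and presentably symmetric monoidal. Let $\mathcal C^d$ denote the subcategory of dualizable objects. The category $\mathrm{Pure}(k)$ of [HP] is recalled in §2.

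**Theorem 1.2.1.** *For every realization there are a rigid category $\mathrm{Syn}(\mathcal C)$ and a fully faithful symmetric monoidal functor $\nu\colon\mathcal C^d\to\mathrm{Syn}(\mathcal C)$ with the following properties.*

1. *There is a map $\tau$ from an invertible object to the unit such that $\mathrm{Syn}(\mathcal C)[\tau^{-1}]\simeq\mathrm{Ind}(\mathcal C^d)$.*
2. *The functor $\nu\circ\mathrm{Re}$ on $\mathrm{Pure}(k)$ extends uniquely to a symmetric monoidal left adjoint $\mathrm{Re}^{\mathrm{syn}}\colon\mathrm{SH}(k)\to\mathrm{Syn}(\mathcal C)$.*
3. *The filtered Betti and étale realizations of* [HP]*, and the functor $\mathrm{Be}_{\mathrm{syn}}$, are obtained from the corresponding $\mathrm{Re}^{\mathrm{syn}}$ by applying colimit-preserving functors.*

The theorem applies to $C_2$-equivariant Betti realization and to Galois-equivariant étale realization. Our target differs from the one proposed in [HP, §6.5]. A change is needed: as stated, the first conjecture there holds trivially for Betti realization, and the second is false (Proposition 4.3.1). We also answer their question on descent for cochains (Theorem 4.3.2).

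### 1.3. Synthetic sheaves

For a variety $S$, define the category of *synthetic sheaves* by
$$\mathrm{Syn}(S)=\mathrm{SH}(S)\otimes_{\mathrm{SH}(k)}\mathrm{Syn}(\mathcal C).$$
Its *pure* objects are built, using extensions and retracts, from proper direct images of Thom spectra on smooth varieties, with coefficients $\nu(c)$.

**Theorem 1.3.1.**

1. *The categories $\mathrm{Syn}(S)$ have six operations. These preserve compact objects, on which Verdier duality holds. The functors $\mathrm{SH}(S)\to\mathrm{Syn}(S)$ commute with the six operations on compact objects.*
2. *Both $\mathrm{SH}(S)$ and $\mathrm{Syn}(S)$ are the categories of additive sheaves of spectra on their pure objects.*
3. *The functors $f^*$, $f_!$ and $\otimes$ preserve weights $\le0$. The functors $f_*$ and $f^!$ preserve weights $\ge0$. Duality exchanges the two conditions.*
4. *For complex Betti realization, the compact objects of $\mathrm{Syn}(S)[\tau^{-1}]$ form a full subcategory of sheaves of spectra on $S(\mathbb C)$.*

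### 1.4. Torsion coefficients

Suppose either that $k=\mathbb C$ and $\Lambda$ is any field, or that $k$ is algebraically closed and $\Lambda$ is a finite field in which $e$ is invertible. Write $D^b_c(S;\Lambda)$ for the constructible derived category, analytic in the first case and étale in the second.

**Theorem 1.4.1.** *There are stable $\infty$-categories and functors*
$$D^{\mathrm{gr}}(S;\Lambda)\longleftarrow D^{\mathrm{fil}}(S;\Lambda)\longrightarrow D^b_c(S;\Lambda),$$
*compatible with the six operations, with the following properties.*

1. *$D^{\mathrm{fil}}$ and $D^{\mathrm{gr}}$ have bounded weight structures satisfying the estimates of Theorem 1.3.1(3).*
2. *For $F,G\in D^{\mathrm{fil}}$, the complex of maps between their underlying sheaves has a finite filtration. Its associated graded is the graded complex of maps from $\mathrm{gr}\,F$ to $\mathrm{gr}\,G$.*
3. *If $\Lambda$ is finite, every constructible complex is a summand of one coming from $D^{\mathrm{fil}}$.*
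4. *Pure objects satisfy the Krull–Schmidt theorem. Every pure object on an open subvariety has a pure extension with no nonzero summand supported on the complement, and this extension is unique up to isomorphism.*
5. *For a complex flag variety, the thick subcategory of $D^{\mathrm{gr}}$ generated by the twists of the Bott–Samelson objects is the mixed modular derived category of* [AR].

### 1.5. A topological model

Cellular motivic spectra over $\mathbb C$ agree with even synthetic spectra after completion at a prime [Ps, GIKR]. We prove a version over a base.

Call a family of proper maps $f_i\colon X_i\to S$ *paved* if each $X_i$ is smooth and each $X_i\times_SX_j$ has a paving by affine spaces. The Bott–Samelson maps to a flag variety form such a family.

**Theorem 1.5.1.** *Fix a paved family over $\mathbb C$. Let $\mathcal P^{\mathrm{top}}$ be the closure, under extensions and retracts, of the sheaves of spectra $\Sigma^{2n}f_{i*}\mathbb S$ on $S(\mathbb C)$. After completion at any prime, the localizing subcategory of $\mathrm{SH}(S)$ generated by the Tate twists of the $f_{i*}\mathbf 1$ is equivalent to the category of additive sheaves of spectra on $\mathcal P^{\mathrm{top}}$.*

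### 1.6. Relation to earlier work

The proof of Theorem 3.2.1 is the argument of [HP, §3], placed in a general setting. Relative Chow weight structures are due to Hébert [Hé] and Bondarko [Bo2], and Lemma 3.3.1 follows their orthogonality computation. The category $\mathrm{Syn}(\mathcal C)$ is a variant of Pstrągowski's construction [Ps]. The difference is that our site contains all dualizable objects and uses covers that split after tensoring with a Thom spectrum. This is what makes $\nu$ monoidal.

Changing the coefficients of a sheaf theory along a monoidal functor is a known method. It appears in work of Drew [Dr], Soergel–Wendt [SW], Ayoub [Ay3], Ho–Li [HL] and Eberhardt–Scholbach [ES]. The graded sheaves of [SW] and [HL] have coefficients of characteristic zero. The modular categories of [AR], [EKe] and [ES] are compared with representation theory in the stratified Tate setting. Here a filtered category links graded sheaves to ordinary sheaves on every variety. The argument for Theorem 1.4.1(4) is the one used for parity sheaves [JMW] and motivic intermediate extensions [Wi]; compare [HW].

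We fall short of two further goals. We do not remove the inversion of $e$; see [AP, ASS] for results at the characteristic. We also do not prove Galois reconstruction in the sense of [BHS, BBX] for any new field.

### Linear overview

Section 2 states the results we use. Section 3 describes motivic spectra over a base in terms of pure objects. Theorems 1.2.1, 1.3.1, 1.4.1 and 1.5.1 are proved in Sections 4, 5, 6 and 7, respectively.

## 2. Recollections

We write $\mathrm{map}$ for mapping spectra, $T=S^{2,1}$ for the Tate sphere, and $p_X$ for the structure map of $X$.

### 2.1. The six operations

We use the following from [Ay1, CD1, BD] and [EKh, §3].

**Recollection 2.1.1.** The functors $f^*,f_*,f_!,f^!$ on $\mathrm{SH}$ preserve colimits. All six operations preserve compact objects, and $D=\mathcal{H}om(-,p_S^!\mathbf 1)$ is an involution on compact objects. Each of the following families compactly generates $\mathrm{SH}(S)$:

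- the $T^n\otimes u_\sharp\mathbf 1$, for $u\colon U\to S$ smooth;
- the $T^n\otimes h_*\mathbf 1$, for $h\colon Y\to S$ proper and $Y$ smooth over $k$.

The category $\mathrm{SH}(k)$ is *rigid*: it is compactly generated, and its compact objects are exactly its dualizable objects.

### 2.2. Pure motivic spectra

**Recollection 2.2.1** ([HP, §3]). Let $\mathrm{Pure}(k)$ be the closure, under extensions and retracts, of the Thom spectra of virtual bundles on smooth proper varieties. It is closed under tensor products and duals.

Colimit-preserving functors from $\mathrm{SH}(k)$ to a cocomplete stable category are equivalent, by restriction, to functors on $\mathrm{Pure}(k)$ that preserve cofiber sequences. The tensor product of $\mathrm{SH}(k)$ is the localized Day convolution, so the same holds for symmetric monoidal functors.

**Recollection 2.2.2** ([HP, §3.1]). We have $\mathrm{MGL}=\operatorname{colim}M_n$, where $M_0=\mathbf 1$ and each $M_n$ is a Thom spectrum on a Grassmannian. The cofiber of the unit $u_n\colon\mathbf 1\to M_n$ is an iterated extension of such Thom spectra. By the Schubert decomposition, both $M_n$ and this cofiber are iterated extensions of powers of $T$.

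By compactness, the multiplication of $\mathrm{MGL}$ restricts, for $N$ large, to a map
$$\mu\colon M_m\otimes M_n\to M_N$$
such that $\mu\circ(u_m\otimes\mathrm{id})$ is the transition map $M_n\to M_N$.

We also use that $\mathrm{MGL}^{a,b}(U)=0$ when $U$ is smooth and $a>2b$. This follows from the slice spectral sequence [Ho, §8].

### 2.3. Additive sheaves and module categories

**Recollection 2.3.1** ([Ps, §2]). Consider a small additive $\infty$-category with a pretopology whose covers are single maps. An additive presheaf of spectra is a sheaf exactly when it carries $a\to b\to c$ to a fiber sequence, for every cover $b\to c$ with fiber $a$. We write $\mathrm{Sh}_\Sigma$ for the category of additive sheaves. Its colimits are computed pointwise.

Sheafification $L$ preserves additivity and is $t$-exact. It kills any bounded-above presheaf whose homotopy classes all vanish locally. The sheaf $L\tau_{\ge0}\mathrm{map}(-,c)$ corepresents evaluation at $c$, and these sheaves are compact generators.

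**Recollection 2.3.2** ([GR, Chapter 1, §9]). Let $\mathcal D$ be a compactly generated $\mathrm{SH}(k)$-module. Define $H(F,G)\in\mathrm{SH}(k)$ by
$$\mathrm{map}(N,H(F,G))=\mathrm{map}(N\otimes F,G).$$
Since $\mathrm{SH}(k)$ is rigid, a colimit-preserving right adjoint of a linear functor is linear. In particular, $H(F,-)$ is linear and preserves colimits when $F$ is compact.

A relative tensor product of two such modules is compactly generated by external products of compact objects. Tensoring adjunctions gives, for $F$ and $F'$ compact,
$$H(F\boxtimes F',G\boxtimes G')\simeq H(F,G)\otimes H(F',G').\tag{2.3.3}$$

## 3. Motivic spectra over a base as sheaves on pure motives

### 3.1. Pure structures

**Definition 3.1.1.** An object $N\in\mathrm{SH}(k)$ is *$\mathrm{MGL}$-connective* if $\mathrm{map}(R,\mathrm{MGL}\otimes N)$ is connective for every $R\in\mathrm{Pure}(k)$.

We will use a standard fact. Suppose a stable category has a set of compact generators with connective mapping spectra between them. If an object receives a connective mapping spectrum from each generator, then it lies in their closure under colimits. To see this, attach cells in successive nonnegative degrees.

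**Lemma 3.1.2.** *The $\mathrm{MGL}$-connective objects are closed under colimits, extensions, retracts and tensor products. They include $\mathrm{Pure}(k)$, and $p_{U*}\mathbf 1$ for $U$ smooth.*

*Proof.* The first three closure properties are clear.

Let $R$ be a Thom spectrum of rank $r$ on a smooth proper variety $X$. The object $p_{U*}\mathbf 1$ is dual to $\Sigma^\infty_+U$, so the Thom isomorphism gives
$$\pi_i\,\mathrm{map}(R,\mathrm{MGL}\otimes p_{U*}\mathbf 1)=\mathrm{MGL}^{-2r-i,-r}(X\times U).$$
This vanishes for $i<0$. Hence $p_{U*}\mathbf 1$ is $\mathrm{MGL}$-connective. Taking $U=\operatorname{Spec}k$, and using that $\mathrm{Pure}(k)$ is closed under products and duals, we see that pure objects are $\mathrm{MGL}$-connective too.

The fact above therefore applies to the generators $\mathrm{MGL}\otimes R$ of the category of $\mathrm{MGL}$-modules. Let $N$ and $N'$ be $\mathrm{MGL}$-connective. Then $\mathrm{MGL}\otimes N\otimes N'$ is in the closure under colimits of the objects $\mathrm{MGL}\otimes R\otimes N'$. Each of these receives connective mapping spectra from $\mathrm{Pure}(k)$. ∎

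**Definition 3.1.3.** A *pure structure* on an $\mathrm{SH}(k)$-module $\mathcal D$ is a full subcategory $\mathcal P$ of compact generators such that:

- $\mathcal P$ is closed under extensions, retracts and the action of $\mathrm{Pure}(k)$;
- $H(P,Q)$ is $\mathrm{MGL}$-connective for all $P,Q\in\mathcal P$.

An object $G$ has *weights $\ge0$* if $H(P,G)$ is $\mathrm{MGL}$-connective for all $P\in\mathcal P$. A compact object $F$ has *weights $\le0$* if $H(F,P)$ is $\mathrm{MGL}$-connective for all $P\in\mathcal P$.

**Lemma 3.1.4.**

1. *If $F$ has weights $\le0$ and $G$ has weights $\ge0$, then $H(F,G)$ is $\mathrm{MGL}$-connective.*
2. *Given pure structures on $\mathcal D$ and $\mathcal D'$, the objects $P\boxtimes P'$ generate, under extensions and retracts, a pure structure on $\mathcal D\otimes_{\mathrm{SH}(k)}\mathcal D'$.*

*Proof.* For (1), apply the fact above to $\mathrm{MGL}$-modules in $\mathcal D$. It places $\mathrm{MGL}\otimes G$ in the closure under colimits of the objects $\mathrm{MGL}\otimes P$. For $R\in\mathrm{Pure}(k)$, the functor $\mathrm{map}(R\otimes F,-)$ preserves colimits and is connective on these objects.

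Part (2) follows from (2.3.3) and Lemma 3.1.2. ∎

### 3.2. Pure sheaves

Let $\mathcal P$ be a small full subcategory of a stable category, containing $0$ and closed under extensions. Declare a map in $\mathcal P$ to be a cover if its fiber lies in $\mathcal P$. Closure under extensions makes covers stable under pullback and composition.

**Theorem 3.2.1.** *Let $\mathcal P$ be a small full subcategory of compact objects of an $\mathrm{SH}(k)$-module. Suppose it contains $0$ and is closed under extensions, retracts and $T^{\pm1}\otimes-$. Suppose also that $\mathrm{map}(Q,\mathrm{MGL}\otimes P)$ is connective for all $P,Q\in\mathcal P$. Then the Yoneda functor identifies the localizing subcategory generated by $\mathcal P$ with $\mathrm{Sh}_\Sigma(\mathcal P)$.*

*Proof.* The Yoneda functor $Y$ takes values in sheaves and preserves colimits.

Let $g\colon\Sigma^{-i}Q\to P$ be a map with $i>0$. It becomes null in $\mathrm{MGL}\otimes P$, hence in some $M_n\otimes P$. By duality, $g$ vanishes on restriction along $M_n^\vee\otimes Q\to Q$. This map is a cover by Recollection 2.2.2.

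It follows that $L\tau_{<0}Y(P)=0$, so $Y(P)=L\tau_{\ge0}Y(P)$ corepresents evaluation at $P$. Thus $Y$ is fully faithful on a set of compact generators and carries them to compact generators. Hence it is an equivalence. ∎

### 3.3. Pure objects over a base

**Lemma 3.3.1.** *Let $g\colon X\to S$ and $h\colon Y\to S$ be maps of varieties, with $Y$ smooth over $k$. Let $\xi$ and $\eta$ be virtual bundles on $X$ and $Y$. Then $H(g_!\Sigma^\xi\mathbf 1,h_*\Sigma^\eta\mathbf 1)$ is $\mathrm{MGL}$-connective. If $X\times_SY$ is paved by affine spaces, it is an iterated extension of powers of $T$.*

*Proof.* Put $Z=X\times_SY$. We have $H=p_{S*}\mathcal Hom$ and $\mathbf 1_Y=\Sigma^{-T_Y}p_Y^!\mathbf 1$, where $T_Y$ is the tangent bundle. Adjunction and base change therefore identify the object in question with
$$p_{Z*}\Sigma^{\eta-\xi-T_Y}p_Z^!\mathbf 1.$$
Stratify $Z$ by smooth locally closed subvarieties $U$ on which these bundles and $T_U$ are trivial. The localization sequences $i_*i^!\to\mathrm{id}\to j_*j^*$ exhibit the object as an iterated extension of objects $T^r\otimes p_{U*}\mathbf 1$. Now apply Lemma 3.1.2.

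In the paved case, take the cells as strata. Virtual bundles on an affine space $U$ are trivial, and $p_{U*}\mathbf 1=\mathbf 1$. ∎

**Corollary 3.3.2.** *The objects $h_*\Sigma^\eta\mathbf 1$, for $h\colon Y\to S$ proper and $Y$ smooth, generate a pure structure $\mathrm{Pure}(S)$ under extensions and retracts. Moreover, $\mathrm{SH}(S)\simeq\mathrm{Sh}_\Sigma(\mathrm{Pure}(S))$.*

*Proof.* Tensoring with a Thom spectrum on a smooth proper $X$ replaces $Y$ by $X\times Y$. Now combine Recollection 2.1.1, Lemma 3.3.1 and Theorem 3.2.1. ∎

## 4. Synthetic realizations

Fix a realization $\mathrm{Re}\colon\mathrm{SH}(k)\to\mathcal C$. We also write $M_n$ for $\mathrm{Re}(M_n)$.

### 4.1. The construction

**Definition 4.1.1.** A map $b\to c$ in $\mathcal C^d$ is a *cover* if, for some $n$, the map $M_n^\vee\otimes c\to c$ lifts to $b$. If $a$ is its fiber, we then call $a\to b\to c$ a *pure sequence*.

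Equivalently, the boundary map $c\to\Sigma a$ becomes null in $\Sigma M_n\otimes a$ for some $n$.

**Lemma 4.1.2.** *Covers are stable under pullback, composition, and tensoring with any object of $\mathcal C^d$.*

*Proof.* Only composition needs an argument. Given covers $b'\to b\to c$, choose lifts $s\colon M_n^\vee\otimes c\to b$ and $t\colon M_m^\vee\otimes b\to b'$. Then
$$M_N^\vee\otimes c\xrightarrow{\ \mu^\vee\otimes\mathrm{id}\ }M_m^\vee\otimes M_n^\vee\otimes c\xrightarrow{\ \mathrm{id}\otimes s\ }M_m^\vee\otimes b\xrightarrow{\ t\ }b'$$
is the required lift. ∎

**Definition 4.1.3.** Put $\mathrm{Syn}(\mathcal C)=\mathrm{Sh}_\Sigma(\mathcal C^d)$ and $\nu(c)=L\tau_{\ge0}\mathrm{map}(-,c)$.

Pure sequences are stable under tensoring. Hence Day convolution descends to $\mathrm{Syn}(\mathcal C)$, and $\nu$ is symmetric monoidal. The objects $\nu(c)$ are dualizable compact generators and include the unit, so $\mathrm{Syn}(\mathcal C)$ is rigid.

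The presheaf $\mathrm{map}(-,c)$ is already a sheaf, so there is a cofiber sequence
$$\nu(c)\to\mathrm{map}(-,c)\to L\tau_{<0}\mathrm{map}(-,c).\tag{4.1.4}$$
The last term takes values in spectra concentrated in negative degrees. Thus $\nu$ is fully faithful.

*Proof of Theorem 1.2.1(1) and (2).* The suspension square of $\Sigma^{-1}\mathbf 1$ gives a map
$$\tau\colon\Sigma\nu(\Sigma^{-1}\mathbf 1)\to\nu(\mathbf 1)$$
whose source is invertible. It acts invertibly on a sheaf $F$ exactly when every map $F(c)\to\Omega F(\Sigma^{-1}c)$ is an equivalence. By [Lu, 1.4.2.13], this says that $F$ is exact. Exact presheaves are sheaves, and they form $\mathrm{Ind}(\mathcal C^d)$. This proves (1).

The boundary map of a cofiber sequence in $\mathrm{Pure}(k)$ becomes null after tensoring its target with $\mathrm{MGL}$, by Lemma 3.1.2. By compactness, the same holds for some $M_n$. So $\mathrm{Re}$ carries the sequence to a pure sequence, and $\nu$ carries that to a cofiber sequence. Recollection 2.2.1 gives (2). ∎

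The next result is the reason that weights survive the change of coefficients.

**Proposition 4.1.5.** *For $a,b\in\mathcal C^d$ we have*
$$\mathrm{map}(\nu a,\mathrm{MGL}\otimes\nu b)\simeq\operatorname{colim}_n\tau_{\ge0}\mathrm{map}(a,M_n\otimes b).$$
*Hence the objects $\nu(c)$ generate a pure structure on $\mathrm{Syn}(\mathcal C)$ under extensions and retracts.*

*Proof.* Let $\Psi=\operatorname{colim}_n\mathrm{map}(-,M_n\otimes b)$, an exact presheaf. We have
$$\mathrm{MGL}\otimes\nu b=\operatorname{colim}_n\nu(M_n\otimes b)=L\tau_{\ge0}\Psi.$$
So it suffices to show that $\tau_{\ge0}\Psi$ is a sheaf.

Let $x\to y\to z$ be a pure sequence with boundary $\partial\colon\Sigma^{-1}z\to x$. Choose $m$ with $(u_m\otimes\mathrm{id})\partial=0$. For any map $g\colon x\to\Sigma^iM_n\otimes b$,
$$(u_m\otimes\mathrm{id})\,g\,\partial=(\mathrm{id}\otimes g)(u_m\otimes\mathrm{id})\,\partial=0.$$
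Composing with $\mu$, we see that $g\partial$ becomes null in $\Sigma^iM_N\otimes b$. Thus $\Psi(\partial)$ is zero on homotopy groups. The long exact sequence of $\Psi(z)\to\Psi(y)\to\Psi(x)$ breaks into short exact sequences. This fiber sequence is therefore preserved by $\tau_{\ge0}$.

The last assertion follows because $R\otimes\nu a=\nu(\mathrm{Re}(R)\otimes a)$ for $R\in\mathrm{Pure}(k)$. ∎

### 4.2. Comparison with the filtered and synthetic Betti realizations

*Proof of Theorem 1.2.1(3).* Let $A$ be an algebra in $\mathcal C$ whose unit factors through $\mathrm{Re}(\mathrm{MGL})$. Tensoring with $A$ splits every pure sequence as a sequence of $A$-modules. So, for any additive functor $\Theta$ from $A$-modules to a cocomplete stable category, the functor $c\mapsto\Theta(A\otimes c)$ carries pure sequences to cofiber sequences. It therefore extends to a colimit-preserving functor on $\mathrm{Syn}(\mathcal C)$.

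Take $\Theta$ to be the Whitehead tower, completed in the étale case. The composite with $\mathrm{Re}^{\mathrm{syn}}$ agrees with the filtered realization of [HP] on $\mathrm{Pure}(k)$, and hence everywhere.

Now take complex Betti realization, and let $\mathrm{Syn}_{\mathrm{MU}}$ be the category of [Ps]. An $\mathrm{MU}_*$-surjection between finite $\mathrm{MU}$-projective spectra splits after tensoring with $\mathrm{MU}$, so it is a cover. Restriction therefore defines a colimit-preserving functor
$$r\colon\mathrm{Syn}(\mathrm{Sp})\to\mathrm{Syn}_{\mathrm{MU}}.$$
Every cover of a finite $\mathrm{MU}$-projective spectrum $a$ is refined by some $M_n^\vee\otimes a\to a$, and this map is a cover in the smaller site. Hence $r\nu(c)$ is connective. By (4.1.4) it is the connective cover of $\mathrm{map}(-,c)$, which is the synthetic analogue of $c$. Thus $r\circ\mathrm{Re}^{\mathrm{syn}}$ agrees with $\mathrm{Be}_{\mathrm{syn}}$ on $\mathrm{Pure}(\mathbb C)$, and hence everywhere. ∎

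Let $k$ and $\Lambda$ be as in §1.4. Write $\mathrm{Fil}(\Lambda)$ and $\mathrm{Gr}(\Lambda)$ for the categories of filtered and graded objects of $D(\Lambda)$.

**Proposition 4.2.1.** *For the realization with values in $D(\Lambda)$, there is a symmetric monoidal equivalence $\mathrm{Syn}(D(\Lambda))\simeq\mathrm{Fil}(\Lambda)$. It carries $\nu$ to $\tau_{\ge*}$, and inverting $\tau$ corresponds to forgetting the filtration.*

*Proof.* The Tate sphere realizes to $\Lambda[2]$. The cofiber of $u_n$ is therefore concentrated in even degrees, and $u_n$ splits. So the covers are exactly the split epimorphisms, and every additive presheaf is a sheaf.

By the Künneth formula, $\tau_{\ge*}$ is symmetric monoidal on perfect complexes. It extends to a symmetric monoidal left adjoint from additive presheaves to $\mathrm{Fil}(\Lambda)$. The object $\tau_{\ge*}\Lambda[n]$ corepresents $F\mapsto\Sigma^{-n}F_n$. These objects are therefore compact generators, and
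$$\mathrm{map}(\tau_{\ge*}\Lambda[n],\tau_{\ge*}c)=\tau_{\ge0}\mathrm{map}(\Lambda[n],c).$$
So the extension is an equivalence. It carries $\tau$ to the transition map of the filtration. ∎

### 4.3. The questions of Haine and Pstrągowski

In [HP, §6.5], the synthetic analogue of $c$ is defined by sheafifying the effective cover of $\mathrm{map}(-,c)$. The first conjecture there says that this functor preserves $\mathrm{Re}(\mathrm{MGL})$-split cofiber sequences. The second identifies the resulting realization of an Artin–Tate object $X$ with the tower $\mathrm{Re}(f_*X)$ of its effective covers.

**Proposition 4.3.1.** *For complex Betti realization, the first conjecture holds and the second fails.*

*Proof.* The effective subcategory defined there is closed under colimits and contains all desuspensions of the unit. It is therefore all of $\mathrm{Sp}$. The proposed synthetic analogue is thus $c\mapsto\mathrm{map}(-,c)$, which preserves all colimits. This proves the first conjecture. It also shows that the proposed realization factors through $\mathrm{Be}$.

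Let $X$ be the cofiber of the motivic Bott element $\Sigma^{0,-1}\mathrm{M}\mathbb F_\ell\to\mathrm{M}\mathbb F_\ell$. It is cellular [Ho], and $\mathrm{Be}(X)=0$. The source of this map is a $(-1)$-slice, so $f_0X=\mathrm M\mathbb F_\ell$. This has nonzero realization, contradicting the second conjecture. ∎

In [HP, §5.4], descent for filtered cochains is proved with integer coefficients and left open in general.

**Theorem 4.3.2.** *Let $A$ be a complex orientable $\mathbb E_1$-ring. Let $X_\bullet\to X$ be a cdh-hypercover of a proper complex variety by smooth proper varieties. Then*
$$W_*C^*(X(\mathbb C);A)\simeq\operatorname{Tot}\,\tau_{\ge*}C^*(X_\bullet(\mathbb C);A).$$

*Proof.* Write $W$ for the $A$-linear filtered Betti realization, and put $h(X)=p_{X*}\mathbf 1$. Let $F_n$ be the fiber of $h(X)\to\operatorname{Tot}_nh(X_\bullet)$. It is compact.

By the homological descent theorem of [HP, §5.2], we have $\operatorname{colim}_n\mathrm{MGL}\otimes F_n^\vee=0$. So for each $n$ there are $m$ and $N$ such that $F_n^\vee\to M_N\otimes F_m^\vee$ is null. Dually, the composite $F_m\to F_n\to M_N\otimes F_n$ is null.

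An orientation gives an $A$-linear retraction of $A\to A\otimes\mathrm{Be}(M_N)$. This gives a natural retraction of $W(-)\to W(M_N\otimes-)$ on $\mathrm{Pure}(\mathbb C)$. By Recollection 2.2.1, the retraction extends to all of $\mathrm{SH}(\mathbb C)$.

Hence $W(F_m)\to W(F_n)$ is null, and $\lim_nW(F_n)=0$. Since $W$ is exact, it commutes with each $\operatorname{Tot}_n$. The result follows. ∎

## 5. Synthetic sheaves

Let $\mathcal R$ be a rigid commutative $\mathrm{SH}(k)$-algebra. Assume that it has a pure structure which contains the unit and is closed under products and duals. The main example is $\mathrm{Syn}(\mathcal C)$, by Proposition 4.1.5. Put
$$\mathrm{SH}(S;\mathcal R)=\mathrm{SH}(S)\otimes_{\mathrm{SH}(k)}\mathcal R.$$
We prove parts (1)–(3) of Theorem 1.3.1 in this generality.

### 5.1. The six operations

*Proof of Theorem 1.3.1(1) and (2).* The functors $f^*$ and $f_!$, and $f_\sharp$ for smooth $f$, are $\mathrm{SH}(k)$-linear. By Recollections 2.1.1 and 2.3.2, so are $f_*$ and $f^!$. Tensoring with $\mathcal R$ preserves linear adjunctions, equivalences and cofiber sequences of linear functors. Base change, localization, the projection formula and smooth duality therefore carry over. Each of these functors acts on $A\boxtimes r$ through $A$, so it preserves compact objects.

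For $A$ compact, $\mathcal Hom(A,-)$ is a colimit-preserving right adjoint of a linear functor. It is therefore linear. For compact $A$ and $r$ we obtain
$$\mathcal Hom(A\boxtimes r,B\boxtimes s)=\mathcal Hom(A,B)\boxtimes(r^\vee\otimes s),\qquad D(A\boxtimes r)=DA\boxtimes r^\vee.$$
External products of compact objects generate all compact objects as a thick subcategory. So $\mathcal Hom$ preserves compact objects, and $D$ is an involution on them.

The same formulas show that any map of rigid algebras $\mathcal R\to\mathcal R'$ commutes with the six operations on compact objects. This applies in particular to $\mathrm{SH}(k)\to\mathcal R$, and proves (1).

Part (2) follows from Corollary 3.3.2, Lemma 3.1.4(2) and Theorem 3.2.1. ∎

### 5.2. The weight estimates

*Proof of Theorem 1.3.1(3).* Let $g\colon X\to S$ be any map of varieties, and let $r\in\mathcal R$ be pure. Then
$$g_!\Sigma^\xi\mathbf 1\boxtimes r\quad\text{has weights}\le0,\tag{5.2.1}$$
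by Lemma 3.3.1, formula (2.3.3) and Lemma 3.1.2.

By base change, $f^*$ and $f_!$ send the generating pure objects to objects of this form. So they send all pure objects to objects of weights $\le0$. Adjunction and Lemma 3.1.4(1) then show that $f_*$ and $f^!$ preserve weights $\ge0$. A second use of adjunction and the same lemma shows that $f^*$ and $f_!$ preserve weights $\le0$.

By the Künneth formula for $g_!$, the product of two generating pure objects also has the form (5.2.1). Hence $\mathcal Hom(P,Q)$ has weights $\ge0$ for $P$ and $Q$ pure. Now let $F$ and $G$ have weights $\le0$. The identity
$$H(P,\mathcal Hom(F,Q))=H(F,\mathcal Hom(P,Q))$$
shows that $\mathcal Hom(F,Q)$ has weights $\ge0$. So $H(F\otimes G,Q)=H(G,\mathcal Hom(F,Q))$ is $\mathrm{MGL}$-connective, and $F\otimes G$ has weights $\le0$.

Finally, for $h\colon Y\to S$ proper and $Y$ smooth, we have $D(h_*\Sigma^\eta\mathbf 1)=h_*\Sigma^{T_Y-\eta}\mathbf 1$. Thus $D$ preserves pure objects. Since $H(DG,DF)=H(F,G)$, it exchanges the two weight conditions. ∎

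### 5.3. The generic fiber

Let $\mathcal D(S)$ be one of the following:

- sheaves of spectra on $S(\mathbb C)$;
- sheaves of complexes of $\Lambda$-modules on $S(\mathbb C)$;
- étale sheaves of complexes of $\Lambda$-modules, with $k$ and $\Lambda$ as in §1.4.

There are symmetric monoidal realizations $\mathrm{SH}(S)\to\mathcal D(S)$. They commute with $f^*$, with $f_\sharp$ for smooth $f$, and with $f_!$ [Ay2, Ay3, CD1, CD2]. In each case $\mathcal C=\mathcal D(\operatorname{Spec}k)$ is rigid. So $\mathrm{Syn}(S)[\tau^{-1}]=\mathrm{SH}(S)\otimes_{\mathrm{SH}(k)}\mathcal C$.

The following includes Theorem 1.3.1(4). In the Betti case it is due to Drew and Ayoub [Dr, Ay3]. We give a proof that covers all three cases.

**Proposition 5.3.1.** *The functor $\mathrm{SH}(S)\otimes_{\mathrm{SH}(k)}\mathcal C\to\mathcal D(S)$ is fully faithful on compact objects.*

*Proof.* Use the first family of generators in Recollection 2.1.1 as sources, and the second as targets. Let $u\colon U\to S$ be smooth, let $h\colon Y\to S$ be proper with $Y$ smooth, and let $a,b\in\mathcal C^d$. In either theory, adjunction gives
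$$\mathrm{map}(u_\sharp\mathbf 1\otimes a,\;h_*p_Y^*b)=\mathrm{map}_{\mathcal C}(p_{Y\sharp}h^*u_\sharp\mathbf 1\otimes a,\;b).$$
The comparison functor commutes with $u_\sharp$, $h^*$, $h_*$ and $p_{Y\sharp}$, compatibly with these adjunctions. Over $\operatorname{Spec}k$ it is the identity. ∎

## 6. Field coefficients

Let $k$ and $\Lambda$ be as in §1.4. By Proposition 4.2.1, $\mathrm{Fil}(\Lambda)$ is an $\mathrm{SH}(k)$-algebra. So is $\mathrm{Gr}(\Lambda)$, through the associated graded functor.

In either category, write $\{n\}$ for tensoring with the image of $\nu(\Lambda[n])$. The finite sums of the objects $\mathbf 1\{n\}$ form a pure structure as in §5. Define $D^{\mathrm{fil}}(S;\Lambda)$ and $D^{\mathrm{gr}}(S;\Lambda)$ to be the categories of compact objects of $\mathrm{SH}(S;\mathrm{Fil}(\Lambda))$ and $\mathrm{SH}(S;\mathrm{Gr}(\Lambda))$.

The functors in Theorem 1.4.1 come from changes of coefficients and from Proposition 5.3.1. They commute with the six operations by §5.1 and the corresponding property of the ordinary realizations [Ay2, CD2].

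### 6.1. Weight structures

*Proof of Theorem 1.4.1(1)–(3).* Each object of $\mathrm{Pure}(k)$ acts as a sum of twists $\{n\}$. The same is true of $\mathrm{MGL}$, and for $\mathrm{MGL}$ one summand is the identity. Hence, for $F$ compact, $H(F,G)$ is $\mathrm{MGL}$-connective exactly when every $\mathrm{map}(F,G\{n\})$ is connective.

In particular, mapping spectra between pure objects are connective. Pure objects generate the category as a thick subcategory. By [Bo1, Theorem 4.3.2], they form the heart of a bounded weight structure. Its two halves are detected by maps from and to the heart, so they are the classes of Definition 3.1.3. Part (1) now follows from §5.2.

For (2), the object $p_{S*}\mathcal Hom(F,G)$ is compact in $\mathrm{Fil}(\Lambda)$. It is thus a perfect complex with a finite filtration whose graded pieces are perfect. Its formation commutes with both changes of coefficients. By Proposition 5.3.1, its underlying complex computes maps of sheaves.

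For (3), the compact objects of the $\tau$-inverted category form a thick subcategory of $D^b_c(S;\Lambda)$. This subcategory contains $u_!\Lambda$ for every finite étale cover $u$ of a locally closed subvariety. Every finitely generated module over the group algebra of a finite group over a field lies in the thick subcategory generated by permutation modules [BG]. Since $\Lambda$ is finite, local systems have finite monodromy. So our subcategory is all of $D^b_c(S;\Lambda)$. Finally, each compact object of the localization is a summand of the image of a compact object. ∎

### 6.2. Minimal extensions

*Proof of Theorem 1.4.1(4).* In both categories $p_{S*}\mathcal Hom(F,G)$ is compact, so the Hom groups are finite-dimensional. The heart is idempotent complete, and hence Krull–Schmidt.

Let $j\colon U\to S$ be an open immersion with complement $i$. For pure $P$ and $Q$ there is a fiber sequence
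$$\mathrm{map}(i^*P,i^!Q)\to\mathrm{map}(P,Q)\to\mathrm{map}(j^*P,j^*Q).$$
The first term is connective by the weight estimates. So $j^*$ is full on the homotopy category of pure objects.

An indecomposable pure object has a local endomorphism ring. Its restriction is therefore zero or indecomposable. Suppose two indecomposables have isomorphic nonzero restrictions, and lift a pair of inverse isomorphisms. The two composites lie outside the radicals, so they are invertible. Together with Krull–Schmidt, this proves uniqueness.

For existence, let $Q$ be pure on $U$. The object $j_!Q$ has weights $\le0$. A weight decomposition gives a cofiber sequence $F\to j_!Q\to P$, with $P$ pure and $F$ of weights $\le-1$. The map $j^*F\to Q$ is null for weight reasons, so $Q$ is a summand of $j^*P$. Decompose $P$ into indecomposables, and keep a set of summands whose restrictions are the indecomposable summands of $Q$. ∎

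### 6.3. Paved families

*Proof of Theorem 1.4.1(5).* Consider any paved family, and let $P=f_{i*}\mathbf 1$ and $Q=f_{j*}\mathbf 1$. By Lemma 3.3.1, $H(P,Q)\in\mathrm{Pure}(k)$. The filtered complex of maps from $P$ to $Q$ is therefore the Whitehead tower of $R\mathrm{Hom}(f_{i*}\Lambda,f_{j*}\Lambda)$.

It follows that $\mathrm{map}(P,Q\{n\})$ is discrete in $D^{\mathrm{gr}}$. It also follows that both maps
$$\mathrm{Hom}_{\mathrm{gr}}(P,Q\{n\})\longleftarrow\mathrm{Hom}_{\mathrm{fil}}(P,Q\{n\})\longrightarrow\mathrm{Hom}(f_{i*}\Lambda,f_{j*}\Lambda[n])$$
are isomorphisms. They respect composition.

A stable category generated by an idempotent complete additive subcategory with discrete mapping spectra is the bounded homotopy category of that subcategory. So the twists of the $f_{i*}\mathbf 1$ generate $K^b(\mathcal A)$ inside $D^{\mathrm{gr}}$. Here $\mathcal A\subset D^b_c$ consists of the summands of finite sums of the $f_{i*}\Lambda[n]$.

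For Bott–Samelson maps, $\mathcal A$ is the category of parity complexes [JMW]. The category $K^b(\mathcal A)$ is then the mixed derived category as defined in [AR]. ∎

## 7. The topological model

*Proof of Theorem 1.5.1.* Use complex Betti realization. Let $\mathcal P^{\mathrm{mot}}\subset\mathrm{SH}(S)$ and $\mathcal P^{\mathrm{syn}}\subset\mathrm{Syn}(S)$ be the closures of the objects $T^n\otimes f_{i*}\mathbf 1$ under extensions and retracts.

Let $P$ and $Q$ be two such generators of $\mathcal P^{\mathrm{mot}}$, and put $N=H(P,Q)$. By Lemma 3.3.1, $N$ is an iterated extension of powers of $T$. So $b=\mathrm{Be}(N)$ is a finite spectrum with even cells, and $\mathrm{Re}^{\mathrm{syn}}(N)=\nu b$. By §5.1 and Proposition 5.3.1, the maps between the motivic, synthetic and topological mapping spectra are
$$\mathrm{map}(\mathbf 1,N)\xrightarrow{\ \alpha\ }(\nu b)(\mathbb S)\xrightarrow{\ \beta\ }b.$$

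*Step 1: the motivic and synthetic categories agree after completion.* By §4.2, $\alpha$ is the map induced by $\mathrm{Be}_{\mathrm{syn}}$. This functor restricts to an equivalence from $\ell$-complete cellular motivic spectra to $\ell$-complete even synthetic spectra; see [Ps, Theorem 7.34] and [HP, §1.6]. Thus $\alpha$ is an equivalence modulo $\ell$.

The functor between the localizing subcategories generated by $\mathcal P^{\mathrm{mot}}$ and $\mathcal P^{\mathrm{syn}}$ preserves colimits and matches their compact generators. On these generators it is fully faithful modulo $\ell$. So it is an equivalence after $\ell$-completion.

*Step 2: the cofiber of $\beta$ is concentrated in degrees $\le-2$.* By (4.1.4), the cofiber is concentrated in degrees $\le-1$. Its $\pi_{-1}$ is the group of sections over $\mathbb S$ of the sheafification of $\pi_{-1}\mathrm{map}(-,b)$.

On some cover $M_n^\vee\to\mathbb S$, such a section is represented by a class in $\pi_{-1}(M_n\otimes b)$. The spectrum $M_n\otimes b$ has even cells, so $\mathrm{MU}_{-1}(M_n\otimes b)=0$. The class therefore dies on a further cover $M_m^\vee\otimes M_n^\vee$. Hence the section is zero.

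*Step 3: the two sites agree.* The property in Step 2 is preserved by extensions and retracts in each variable. So for all $P,Q\in\mathcal P^{\mathrm{syn}}$, the map from the synthetic to the topological mapping spectrum is an isomorphism on $\pi_i$ for $i\ge-1$.

The cases $i\ge0$ show that $\mathcal P^{\mathrm{syn}}$ embeds fully faithfully in sheaves of spectra on $S(\mathbb C)$. Its image is closed under retracts, since $\mathcal P^{\mathrm{syn}}$ is idempotent complete. The case $i=-1$ shows that every extension of two objects of the image lifts to an extension in $\mathcal P^{\mathrm{syn}}$. Thus $\mathcal P^{\mathrm{syn}}\to\mathcal P^{\mathrm{top}}$ is an equivalence, and it identifies the covers on the two sides.

By Theorem 3.2.1, the localizing subcategory generated by $\mathcal P^{\mathrm{syn}}$ is $\mathrm{Sh}_\Sigma(\mathcal P^{\mathrm{top}})$. Together with Step 1, this proves the theorem. ∎
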